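\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newcommand\coarse{\bullet}
\newcommand\fine{\circ}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\gen}{gen}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\dev}{dev}
\newcommand{\const}[1]{C_{\mathrm{#1}}}
\newcommand{\norm}[2]{\|#1\|_{#2}}
\newcommand{\inner}[3]{\langle #1,#2\rangle_{#3}}
\newcommand\refine{\mathtt{refine}}
\newcommand\N{\mathbb N}
\newcommand\R{\mathbb R}
\newcommand\T{\mathbb T}
\newcommand\II{\mathcal I}
\newcommand\KK{\mathcal K}
\newcommand\MM{\mathcal M}
\newcommand\PP{\mathcal P}
\newcommand\RR{\mathcal R}
\newcommand\Sp{\mathcal S^p}
\newcommand\TT{\mathcal T}
\newcommand\UU{\mathcal U}
\newcommand\nn{\boldsymbol n}
\newcommand\uu{\boldsymbol u}
\newcommand\x{\boldsymbol x}
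\newcommand\y{\boldsymbol y}
\newcommand\uext{u^{\mathrm{ext}}}
\newcommand\eps{\varepsilon}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{algorithm}[theorem]{Algorithm}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{Instance optimality\\ of an adaptive hybrid FEM-BEM method\\ for every bulk parameter smaller than one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the adaptive hybrid FEM-BEM method for full-space transmission problems, for which Gantner and Ruggeri proved optimal algebraic rates if the D\"orfler parameter $\theta$ is sufficiently small.
We show that the same algorithm is instance optimal for every $0<\theta<1$: each computed mesh is at least as good as every bisection mesh that is smaller by a fixed factor, and this factor does not depend on the data.
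The result holds in two and three dimensions and for all polynomial degrees, and it fails for $\theta=1$.
The proof also gives instance optimality of the standard adaptive FEM with D\"orfler marking for the Poisson problem in any dimension $d\ge2$.
\end{abstract}
\maketitle

\section{Introduction}

Let $\Omega\subset\R^d$, $d\in\{2,3\}$, be a bounded polytopal Lipschitz domain with boundary $\Gamma$ and outer normal $\nn$. We study the adaptive approximation of the transmission problem
\begin{subequations}\label{eq:transmission}
\begin{alignat}{2}
-\Delta u&=f&\quad&\text{in }\Omega,\\
-\Delta\uext&=0&&\text{in }\R^d\setminus\overline\Omega,\\
u-\uext=g,\quad\partial_{\nn}(u-\uext)&=\phi&&\text{on }\Gamma,\\
\uext(\x)&=c\log|\x|+\mathcal O(|\x|^{-1})&&\text{as }|\x|\to\infty,
\end{alignat}
\end{subequations}
where $c\in\R$ is free for $d=2$ and $c=0$ for $d=3$.

The hybrid method of Fredkin and Koehler~\cite{fk90} computes $u$ from one Neumann problem and one Dirichlet problem in $\Omega$, which are linked by the double-layer operator. Gantner and Ruggeri~\cite{gr24} derived a residual error estimator $\eta$ for this method and used it to steer the loop
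\begin{equation*}
\mathrm{SOLVE}\quad\rightarrow\quad\mathrm{ESTIMATE}\quad\rightarrow\quad\mathrm{MARK}\quad\rightarrow\quad\mathrm{REFINE}
\end{equation*}
with D\"orfler marking~\cite{doerfler96}. Their main theorem gives linear convergence for every bulk parameter $0<\theta\le1$, and optimal algebraic rates if $\theta$ lies below a threshold $\theta_\star$ that depends on generic constants. This is the usual form of optimality in the theory of~\cite{stevenson07,ckns08,cfpp14}, which also covers classical FEM-BEM couplings~\cite{feischl22}.

Such a theorem leaves two questions open. The first is whether the threshold is needed. It cannot be removed by means of the axioms of adaptivity alone~\cite{dk21}. For the Poisson problem with homogeneous Dirichlet conditions, Diening and Storn~\cite{ds26} have recently proved optimal rates for all $\theta<1$. The second question is whether the computed meshes are nearly the best ones of their size. This property is called \emph{instance optimality}. It is stronger than rate optimality, which compares only the suprema of $N^s$ times the error over all mesh sizes $N$. For a loop without coarsening, it was proved by Diening, Kreuzer, and Stevenson~\cite{dks16} for the two-dimensional Poisson problem and a modified maximum strategy; see~\cite{ks16,ip21} for extensions and~\cite{li26} for optimal rates of the unmodified maximum strategy. We know of no instance optimality result for D\"orfler marking, even for small $\theta$, and of none for such a loop in three dimensions.

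In this work, we answer both questions for the algorithm of~\cite{gr24}. For every $0<\theta<1$, there is a constant $C$, independent of the data, such that the adaptive meshes $\TT_\ell$ and all conforming bisection meshes $\TT_\star$ satisfy
\begin{equation*}
\#\TT_\ell\ge C\,\#\TT_\star\quad\Longrightarrow\quad\eta_\ell\le\eta_\star .
\end{equation*}
Optimal rates for all $\theta<1$ are a consequence, and the statement is false for $\theta=1$. The same result holds for the standard adaptive FEM for the Poisson problem in any dimension $d\ge 2$, where it strengthens the main theorem of~\cite{ds26}.

The proof has two parts. First, we compare the mesh $\TT_j$ with the finest common coarsening of $\TT_\star$ and the \emph{later} adaptive mesh $\TT_{j+m}$. In this way, each bisection in $\TT_\star$ pays for at most $m$ adaptive steps. Common coarsenings also appear in the lower diamond estimate of~\cite{dks16}. We control the error on them by the localization of best approximation errors from~\cite{afkpp13,veeser16}.

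Second, we verify the property of \emph{estimator concentration}, which was introduced in~\cite{ds26}. There, it is derived from fractional Sobolev stability of the Ritz projection. Here, the Dirichlet datum depends nonlocally on a discrete solution, and we proceed differently. We expand gradients in a piecewise polynomial multilevel basis as in~\cite{alpert93} and show that all operators in the method map sparse expansions to nearly sparse ones. This viewpoint is borrowed from adaptive wavelet methods~\cite{cdd01}. We also use a strengthened Cauchy--Schwarz inequality of the type known from multilevel methods~\cite{xu92}, and the splitting into near field and far field from~\cite{fkmp13,affkmp17}.

\subsection{Outline}
Section~\ref{sec:preliminaries} introduces integral operators, meshes, and discrete spaces. Section~\ref{sec:hybrid} recalls the hybrid method and its estimator, and gives a formula for the error. Section~\ref{sec:adaptivity} contains the algorithm and the main result (Theorem~\ref{thm:main}), which we reduce to two properties of the estimator. These are verified in Section~\ref{sec:properties}. Section~\ref{sec:further} treats the case $\theta=1$ and the Poisson problem.

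\subsection{General notation}
The $L^2$-norm and the $L^2$-scalar product on a set $\omega$ are denoted by $\norm{\cdot}{\omega}$ and $\inner{\cdot}{\cdot}{\omega}$. The notation $A\lesssim B$ means $A\le CB$ with a constant that depends only on $\Omega$, the initial mesh $\TT_0$, and the polynomial degree $p$. If also $B\lesssim A$, we write $A\eqsim B$. All named constants $\const{\cdots}$ are taken to be at least $1$.

\section{Preliminaries}\label{sec:preliminaries}

\subsection{Integral operators}
Let $G$ be the fundamental solution of $-\Delta$ in $\R^d$. For $v\in H^1(\Omega)$, we denote the double-layer potential of its trace by
\begin{equation*}
\KK v(\x):=\int_\Gamma\partial_{\nn(\y)}G(\x-\y)\,v(\y)\,{\rm d}\y\quad\text{for }\x\in\Omega .
\end{equation*}
The operator $\KK$ is bounded on $H^1(\Omega)$, the function $\KK v$ is harmonic, and $\KK1=-1$. The trace of $\KK v$ is $(K-1/2)(v|_\Gamma)$, where the double-layer operator $K$ is bounded on $H^{1/2}(\Gamma)$ and on $H^1(\Gamma)$; see~\cite{mclean00}.

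Let $\widetilde Q$ be the orthogonal projection of $L^2(\R^d)^d$ onto the curl-free fields, i.e., the Fourier multiplier with symbol $\xi\xi^\top/|\xi|^2$. We extend fields on $\Omega$ by zero and set $QF:=(\widetilde QF)|_\Omega$. Then $Q$ is self-adjoint on $L^2(\Omega)^d$ with norm at most $1$. Green's formula gives $\KK v+v=-\operatorname{div}(G*\nabla v)$ in $\Omega$, where $\nabla v$ is extended by zero. Hence,
\begin{equation}\label{eq:KQ}
\nabla\KK v=(Q-1)\nabla v\quad\text{for all }v\in H^1(\Omega).
\end{equation}
If $F$ vanishes on an open subset of $\R^d$, then $\widetilde QF$ is curl-free and divergence-free there, and so its components are harmonic there.

\subsection{Meshes}
We use newest vertex bisection, starting from a conforming triangulation $\TT_0$ into open simplices that satisfies the usual matching condition of~\cite[Section~4]{stevenson08}. The set of all conforming triangulations obtained from $\TT_0$ by finitely many bisections is denoted by $\T$, and its members are called meshes. For $\MM\subseteq\TT_\coarse\in\T$, let $\refine(\TT_\coarse,\MM)$ be the coarsest mesh refining $\TT_\coarse$ in which all elements of $\MM$ are bisected.

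The elements of $\TT_0$ and all their descendants are called \emph{cells}. The generation $\gen S$ of a cell $S$ is the number of bisections that lead to it. We add $\Omega$ as a cell of generation $-1$ whose children are the elements of $\TT_0$, so that the cells form a tree. The simplices in this tree are uniformly shape regular, and
\begin{equation*}
h_S:=|S|^{1/d}\eqsim\diam S\eqsim2^{-(\gen S)/d}.
\end{equation*}
The matching condition enters only through the following two facts.
\begin{itemize}
\item[(R1)] There is $\const{loc}\in\N$ such that, for each cell $S$ created by $\refine(\TT_\coarse,\MM)$, some $T\in\MM$ satisfies $\gen S\le\gen T+\const{loc}$ and $\dist(S,T)\le\const{loc}2^{-(\gen S)/d}$; see~\cite[Theorems~5.1 and~5.2]{stevenson08}.
\item[(R2)] Every sequence $\TT_{j+1}=\refine(\TT_j,\MM_j)$ starting from $\TT_0$ satisfies
\begin{equation*}
\#\TT_\ell-\#\TT_0\le\const{cls}\sum_{j<\ell}\#\MM_j\quad\text{and}\quad\#\TT_{\ell+1}\le\const{son}\#\TT_\ell,
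\end{equation*}
where $\const{son}\ge2$; see~\cite{bdd04,stevenson08} and~\cite{gss14}, respectively.
\end{itemize}

For a mesh $\TT_\coarse$, let $\II_\coarse$ be the set of all ancestors of its elements, including $\Omega$. Then
\begin{equation}\label{eq:count}
\#\II_\coarse=\#\TT_\coarse-\#\TT_0+1 .
\end{equation}
We write $\TT_\coarse\le\TT_\fine$ if $\TT_\fine$ refines $\TT_\coarse$, i.e., if $\II_\coarse\subseteq\II_\fine$. For two meshes $\TT_a,\TT_b$, the overlay $\TT_a\vee\TT_b$ is the partition with ancestor set $\II_a\cup\II_b$. It belongs to $\T$; see~\cite{stevenson07,ckns08}. The finest common coarsening $\TT_a\wedge\TT_b$ is the partition with ancestor set $\II_a\cap\II_b$. The next fact is known (cf.~\cite{dks16}), and we include a proof that works in all dimensions.

\begin{lemma}\label{lem:meet}
It holds that $\TT_a\wedge\TT_b\subseteq\TT_a\cup\TT_b$ and $\TT_a\wedge\TT_b\in\T$.
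\end{lemma}

\begin{proof}
An element of $\TT_a\wedge\TT_b$ has its parent in $\II_a\cap\II_b$ but does not lie in both sets. This gives the inclusion. For conformity, it suffices to consider two touching elements $T\in\TT_a$ and $T'\in\TT_b$ of $\TT_a\wedge\TT_b$. Take $\x$ in the relative interior of the convex set $\overline T\cap\overline{T'}$, and let $\sigma$ and $\sigma'$ be the smallest closed subsimplices of $T$ and $T'$ that contain $\x$. Some element $T''\subseteq T$ of $\TT_b$ has $\x$ in its closure. Since $\TT_b$ is conforming, $\sigma'\subseteq\overline{T''}\subseteq\overline T$. Every convex subset of $\overline T$ with $\x$ in its relative interior lies in $\sigma$. Thus, $\sigma'\subseteq\sigma$ and $\overline T\cap\overline{T'}\subseteq\sigma$. By symmetry, $\sigma=\sigma'=\overline T\cap\overline{T'}$.
\end{proof}

For $T\in\TT_\coarse$, the patch $\omega_\coarse(T)$ is the union of all elements that touch $T$. Their number and the differences of their generations are uniformly bounded. There is a uniform $c_0>0$ such that elements $T,T'\in\TT_\coarse$ that do not touch satisfy $\dist(T,T')\ge2c_0\max\{h_T,h_{T'}\}$. Indeed, the sum of the hat functions of the vertices of $T$ equals $1$ on $T$ and $0$ on $T'$, and its Lipschitz constant is $\lesssim h_T^{-1}$ because $\Omega$ is a Lipschitz domain. Therefore, the sets
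\begin{equation*}
B_T:=\{\x\in\R^d:\dist(\x,T)<c_0h_T\},\quad T\in\TT_\coarse,
\end{equation*}
have uniformly bounded overlap, and $B_T\cap\Omega\subseteq\overline{\omega_\coarse(T)}$.

\subsection{Discrete spaces}
Fix $p\in\N$. Let $\PP^p(\TT_\coarse)$ be the space of piecewise polynomials of degree at most $p$, and set $\Sp(\TT_\coarse):=\PP^p(\TT_\coarse)\cap H^1(\Omega)$ and $\Sp_0(\TT_\coarse):=\PP^p(\TT_\coarse)\cap H_0^1(\Omega)$. We use the $L^2(\Omega)^d$-orthogonal projections
\begin{equation*}
E_\coarse\text{ onto }\PP^{p-1}(\TT_\coarse)^d,\qquad P_\coarse\text{ onto }\nabla\Sp(\TT_\coarse),\qquad P^0_\coarse\text{ onto }\nabla\Sp_0(\TT_\coarse).
\end{equation*}
The $L^2$-projections onto piecewise polynomials of degree $p-1$ in $\Omega$ and on $\Gamma$ are denoted by $\Pi^\Omega_\coarse$ and $\Pi_\coarse^\Gamma$.

Let $J_\coarse:H^1(\Omega)\to\Sp(\TT_\coarse)$ be a Scott--Zhang projection~\cite{sz90}. The value $(J_\coarse v)(\y)$ at a Lagrange point $\y$ is a weighted mean of $v$ over a face or an element whose closure contains $\y$, and it equals $v(\y)$ if $v$ is a polynomial of degree $p$ there. For $\y\in\Gamma$, a face on $\Gamma$ is used. Hence, $J_\coarse$ preserves zero traces, and $J_\coarse^\Gamma(v|_\Gamma):=(J_\coarse v)|_\Gamma$ is well defined. We abbreviate
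\begin{equation*}
a_T(\psi):=h_T^{-1}\norm{\psi}{T}+\norm{\nabla\psi}{T},
\end{equation*}
so that the trace inequality reads $\norm{\psi}{\partial T}\lesssim h_T^{1/2}a_T(\psi)$. The following estimate goes back to~\cite{afkpp13,veeser16}.

\begin{lemma}\label{lem:local}
For $v\in H^1(\Omega)$ and $T\in\TT_\coarse\in\T$, it holds that
\begin{equation*}
a_T(v-J_\coarse v)\lesssim\norm{(1-E_\coarse)\nabla v}{\omega_\coarse(T)}.
\end{equation*}
\end{lemma}

\begin{proof}
Set $\eps_T:=\norm{(1-E_\coarse)\nabla v}{T}$. The polynomial field $E_\coarse\nabla v|_T$ has the same curl as $(E_\coarse-1)\nabla v$. Measuring this curl in $H^{-1}$ on a reference simplex and using equivalence of norms in finite dimensions, we see that the distance of this field to $\nabla\PP^p(T)$ is $\lesssim\eps_T$. With the Poincar\'e inequality, we obtain $q_T\in\PP^p(T)$ with $a_T(v-q_T)\lesssim\eps_T$.

Let $\y$ be a Lagrange point of $T$. The trace inequality gives $|q_{T'}(\y)-q_{T''}(\y)|\lesssim h_T^{1-d/2}(\eps_{T'}+\eps_{T''})$ whenever $T'$ and $T''$ share a face that contains $\y$. It also gives $|(J_\coarse v-q_{T'})(\y)|\lesssim h_T^{1-d/2}\eps_{T'}$ for an element $T'$ whose closure contains the averaging set of $\y$. Since $\Omega$ is a Lipschitz domain, the elements around $\y$ are connected through faces containing $\y$. This bounds all nodal values of $J_\coarse v-q_T$ on $T$, and scaling proves the claim.
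\end{proof}

\section{Hybrid FEM-BEM method}\label{sec:hybrid}

As in~\cite{gr24}, we assume that $f\in L^2(\Omega)$, $\phi\in L^2(\Gamma)$, $g\in H^1(\Gamma)$, and $\inner{f}{1}{\Omega}+\inner{\phi}{1}{\Gamma}=0$. The last condition can be achieved by an explicit change of $\uext$; see~\cite[Remark~3.1]{gr24}. Let $\widetilde g\in H^1(\Omega)$ be an extension of $g$. The solution of~\eqref{eq:transmission} splits as $u=u_1+u_2$, where $u_1\in H^1(\Omega)$ has mean zero,
\begin{equation*}
-\Delta u_1=f\text{ in }\Omega,\qquad\partial_{\nn}u_1=\phi\text{ on }\Gamma,\qquad\text{and}\qquad u_2=\KK(u_1-\widetilde g).
\end{equation*}
The discrete solution on $\TT_\coarse\in\T$ is $u_\coarse:=u_{1,\coarse}+u_{2,\coarse}$, with $u_{1,\coarse},u_{2,\coarse}\in\Sp(\TT_\coarse)$ defined as follows:
\begin{itemize}
\item[(i)] The function $u_{1,\coarse}$ has mean zero, and $\inner{\nabla u_{1,\coarse}}{\nabla v}{\Omega}=\inner{f}{v}{\Omega}+\inner{\phi}{v}{\Gamma}$ for all $v\in\Sp(\TT_\coarse)$.
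\item[(ii)] It holds that $u_{2,\coarse}|_\Gamma=J^\Gamma_\coarse(K-1/2)(u_{1,\coarse}-g)$ and $\inner{\nabla u_{2,\coarse}}{\nabla v}{\Omega}=0$ for all $v\in\Sp_0(\TT_\coarse)$.
\end{itemize}
We write $\uu:=(u_1,u_2)$, $\uu_\coarse:=(u_{1,\coarse},u_{2,\coarse})$, and $e_{i,\coarse}:=u_i-u_{i,\coarse}$.

\subsection{\textsl{A~priori} error representation}
By Lemma~\ref{lem:local}, the rule
\begin{equation*}
X_\coarse(1-E_\coarse)\nabla v:=\nabla(1-J_\coarse)v\quad\text{for }v\in H^1(\Omega)
\end{equation*}
defines a uniformly bounded linear operator $X_\coarse$ on the subspace $(1-E_\coarse)\nabla H^1(\Omega)$ of $L^2(\Omega)^d$.

\begin{proposition}\label{prop:error}
With $Y_i:=(1-E_\coarse)\nabla u_i$, it holds that
\begin{subequations}\label{eq:error}
\begin{align}
\nabla e_{1,\coarse}&=(1-P_\coarse)X_\coarse Y_1,\\
\nabla e_{2,\coarse}&=(Q-1)\nabla e_{1,\coarse}+(1-P^0_\coarse)X_\coarse\big[Y_2-(1-E_\coarse)(Q-1)\nabla e_{1,\coarse}\big].
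\end{align}
\end{subequations}
In particular,
\begin{equation}\label{eq:cea}
\norm{(1-E_\coarse)\nabla\uu}{\Omega}\le\norm{\nabla(\uu-\uu_\coarse)}{\Omega}\lesssim\norm{(1-E_\coarse)\nabla\uu}{\Omega}.
\end{equation}
\end{proposition}

\begin{proof}
The first identity follows from $\nabla u_{1,\coarse}=P_\coarse\nabla u_1$ and $(1-P_\coarse)\nabla J_\coarse u_1=0$. For the second, set $w:=\KK(u_{1,\coarse}-\widetilde g)=u_2-\KK e_{1,\coarse}$. By~(ii), we have $\nabla u_{2,\coarse}=(1-P^0_\coarse)\nabla J_\coarse w$. Since $w$ is harmonic, $P_\coarse^0\nabla w=0$. Hence, $\nabla(w-u_{2,\coarse})=(1-P^0_\coarse)\nabla(1-J_\coarse)w$, and it remains to insert~\eqref{eq:KQ}. The upper bound in~\eqref{eq:cea} follows from~\eqref{eq:error}, and the lower bound from $E_\coarse\nabla\uu_\coarse=\nabla\uu_\coarse$.
\end{proof}

\subsection{\textsl{A~posteriori} error estimation}
The error indicators of~\cite{gr24} are
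\begin{equation}\label{eq:estimator}
\begin{split}
\eta_\coarse(T)^2&:=h_T^2\norm{f+\Delta u_{1,\coarse}}{T}^2+h_T^2\norm{\Delta u_{2,\coarse}}{T}^2+h_T\sum_{i=1}^2\norm{[\![\partial_{\nn}u_{i,\coarse}]\!]}{\partial T\cap\Omega}^2\\
&\quad+h_T\norm{\phi-\partial_{\nn}u_{1,\coarse}}{\partial T\cap\Gamma}^2+h_T\norm{(1-\Pi^\Gamma_\coarse)\nabla_\Gamma(K-1/2)(u_{1,\coarse}-g)}{\partial T\cap\Gamma}^2 .
\end{split}
\end{equation}
For $\RR\subseteq\TT_\coarse$, we set $\eta_\coarse(\RR)^2:=\sum_{T\in\RR}\eta_\coarse(T)^2$, and $\eta_\coarse:=\eta_\coarse(\TT_\coarse)$. The total error is $\err_\coarse:=\norm{\uu-\uu_\coarse}{H^1(\Omega)}+\osc_\coarse$. Here, $\osc_\coarse^2$ is the sum over all $T\in\TT_\coarse$ of $h_T^2\norm{(1-\Pi_\coarse^\Omega)f}{T}^2$, of $h_T\norm{(1-\Pi_\coarse^\Gamma)\phi}{\partial T\cap\Gamma}^2$, and of the last term in~\eqref{eq:estimator}. We use the following known facts.

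\begin{proposition}\label{prop:known}
All meshes $\TT_\coarse\le\TT_\fine$ satisfy
\begin{align}
\label{eq:reliability}
\eta_\coarse&\eqsim\err_\coarse,\\
\label{eq:stability}
|\eta_\fine(\TT_\coarse\cap\TT_\fine)-\eta_\coarse(\TT_\coarse\cap\TT_\fine)|&\lesssim\norm{\nabla(\uu_\fine-\uu_\coarse)}{\Omega},\\
\label{eq:monotone}
\eta_\fine&\le\const{mon}\eta_\coarse,
\end{align}
where $\const{mon}$ depends only on $\Omega$, $\TT_0$, and $p$.
\end{proposition}

For~\eqref{eq:reliability} and~\eqref{eq:stability}, see~\cite[Proposition~3.5, Remark~4.3, and Section~5.1]{gr24}. The bound~\eqref{eq:monotone} follows from~\cite[Sections~5.1--5.3]{gr24} by~\cite[Lemma~3.5]{cfpp14}.

\section{Adaptive algorithm \& Instance optimality}\label{sec:adaptivity}

\subsection{Adaptive algorithm}
For $\const{mark}=1$, the following algorithm is~\cite[Algorithm~4.1]{gr24}.

\begin{algorithm}\label{alg}
\textbf{Input:} Mesh $\TT_0$, degree $p$, parameters $0<\theta\le1$ and $\const{mark}\ge1$.\\
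\textbf{Loop:} For $\ell=0,1,2,\dots$, do the following:
\begin{itemize}
\item[\rm(i)] {\bf SOLVE:} Compute $u_{1,\ell}$ and $u_{2,\ell}$ on $\TT_\ell$.
\item[\rm(ii)] {\bf ESTIMATE:} Compute $\eta_\ell(T)$ for all $T\in\TT_\ell$.
\item[\rm(iii)] {\bf MARK:} Choose $\MM_\ell\subseteq\TT_\ell$ with $\theta\eta_\ell^2\le\eta_\ell(\MM_\ell)^2$ such that $\#\MM_\ell\le\const{mark}\#\RR$ for every $\RR\subseteq\TT_\ell$ with $\theta\eta_\ell^2\le\eta_\ell(\RR)^2$.
\item[\rm(iv)] {\bf REFINE:} Set $\TT_{\ell+1}:=\refine(\TT_\ell,\MM_\ell)$.
\end{itemize}
\textbf{Output:} Meshes $\TT_\ell$, solutions $\uu_\ell$, and estimators $\eta_\ell$ for $\ell\in\N_0$.
\end{algorithm}

The first part of~\cite[Theorem~4.2]{gr24}, whose proof does not use the cardinality of $\MM_\ell$, provides constants $\const{lin}$ and $0<\rho_{\rm lin}<1$, depending only on $\Omega$, $\TT_0$, $p$, and $\theta$, with
\begin{equation}\label{eq:linear}
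\eta_{\ell+j}\le\const{lin}\rho_{\rm lin}^j\eta_\ell\quad\text{for all }\ell,j\in\N_0 .
\end{equation}

\subsection{Instance optimality}
For $N\in\N_0$ and $s>0$, let
\begin{equation*}
\T_N:=\{\TT_\coarse\in\T:\#\TT_\coarse-\#\TT_0\le N\}\quad\text{and}\quad\const{apx}^\eta(s):=\sup_{N\in\N_0}\min_{\TT_\coarse\in\T_N}(N+1)^s\eta_\coarse .
\end{equation*}

\begin{theorem}\label{thm:main}
Let $0<\theta<1$. There exist $\const{card}$, $\const{inst}$, and $\const{cmp}$ such that, for all $\ell\in\N_0$ and all $\TT_\star\in\T$, Algorithm~\ref{alg} satisfies
\begin{align}
\label{eq:instance}
\const{card}(\#\TT_\star-\#\TT_0)\le\#\TT_\ell-\#\TT_0\quad&\Longrightarrow\quad\eta_\ell\le\const{inst}\eta_\star,\\
\label{eq:instance1}
\const{cmp}\#\TT_\star\le\#\TT_\ell\quad&\Longrightarrow\quad\eta_\ell\le\eta_\star .
\end{align}
In particular, it holds for all $s>0$ that
\begin{equation}\label{eq:rates}
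(\const{son}\#\TT_0)^{-s}\const{apx}^\eta(s)\le\sup_{\ell\in\N_0}(\#\TT_\ell-\#\TT_0+1)^s\eta_\ell\le\const{inst}\const{card}^s\const{apx}^\eta(s).
\end{equation}
The three constants depend only on $\Omega$, $\TT_0$, $p$, $\theta$, and $\const{mark}$.
\end{theorem}

\begin{proof}
We use two properties, which are verified in Sections~\ref{sec:meet} and~\ref{sec:concentration}. Their constants depend only on $\Omega$, $\TT_0$, $p$, and, where indicated, on $\eps$.
\begin{itemize}
\item[(P1)] \emph{Stability under common coarsening.} For all $\TT_a,\TT_b\in\T$, the estimator on $\TT_\wedge:=\TT_a\wedge\TT_b$ satisfies $\eta_\wedge\le\const{meet}(\eta_a+\eta_b)$.
\item[(P2)] \emph{Estimator concentration} (cf.~\cite{ds26}). For each $\eps>0$, there is $C_\eps\ge1$ such that, for all meshes $\TT_\coarse\le\TT_\fine$, some $\RR\subseteq\TT_\coarse$ satisfies
\begin{equation*}
\#\RR\le C_\eps(\#\TT_\fine-\#\TT_\coarse)\quad\text{and}\quad\eta_\coarse(\TT_\coarse\setminus\RR)\le C_\eps\eta_\fine+\eps\eta_\coarse .
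\end{equation*}
\end{itemize}
Set $\eps:=(1-\theta)^{1/2}/2$ and $\kappa:=\eps/(2C_\eps\const{mon}\const{meet})$, and fix $m\in\N$ with $\const{lin}\rho_{\rm lin}^m\le\kappa$. We abbreviate $N_\ell:=\#\TT_\ell-\#\TT_0$ and $N_\star:=\#\TT_\star-\#\TT_0$.

{\bf Step~1:} We show that
\begin{equation}\label{eq:marked}
\eta_\star\le\kappa\eta_j\quad\Longrightarrow\quad\#\MM_j\le\const{mark}C_\eps\,\#\big((\II_{j+m}\setminus\II_j)\cap\II_\star\big).
\end{equation}
Consider the mesh
\begin{equation*}
\TT_\fine:=\TT_j\vee(\TT_{j+m}\wedge\TT_\star),\quad\text{for which}\quad\II_\fine\setminus\II_j=(\II_{j+m}\setminus\II_j)\cap\II_\star .
\end{equation*}
By~\eqref{eq:monotone}, (P1), and~\eqref{eq:linear},
\begin{equation*}
\eta_\fine\le\const{mon}\const{meet}(\eta_{j+m}+\eta_\star)\le2\kappa\const{mon}\const{meet}\eta_j=\eps C_\eps^{-1}\eta_j .
\end{equation*}
Thus, (P2) gives $\RR\subseteq\TT_j$ with $\#\RR\le C_\eps\#(\II_\fine\setminus\II_j)$ and $\eta_j(\TT_j\setminus\RR)^2\le4\eps^2\eta_j^2=(1-\theta)\eta_j^2$. This set satisfies the D\"orfler criterion, and~\eqref{eq:marked} follows.

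{\bf Step~2:} We prove~\eqref{eq:instance}. Choose an integer $\const{card}>m\const{cls}\const{mark}C_\eps$ and set $\const{inst}:=\const{lin}/\kappa$. If $N_\star=0$, the claim follows from~\eqref{eq:linear}. Let $N_\star\ge1$ and $\const{card}N_\star\le N_\ell$, and suppose that $\eta_\star\le\kappa\eta_j$ for all $j<\ell$. The sets $\II_j$ increase with $j$. Hence, each cell lies in $\II_{j+m}\setminus\II_j$ for at most $m$ indices $j$, and $\Omega$ lies in none of these sets. With (R2), \eqref{eq:marked}, and~\eqref{eq:count}, we obtain the contradiction
\begin{equation*}
N_\ell\le\const{cls}\sum_{j<\ell}\#\MM_j\le m\const{cls}\const{mark}C_\eps N_\star<\const{card}N_\star .
\end{equation*}
Therefore, $\kappa\eta_j<\eta_\star$ for some $j<\ell$, and $\eta_\ell\le\const{lin}\eta_j\le\const{inst}\eta_\star$.

{\bf Step~3:} We prove~\eqref{eq:instance1}. Choose $n\in\N$ with $\const{lin}\rho_{\rm lin}^n\const{inst}\le1$ and set $\const{cmp}:=\const{son}^n\const{card}$. If $\const{cmp}\#\TT_\star\le\#\TT_\ell$, then (R2) implies that $\ell\ge n$ and $\#\TT_{\ell-n}\ge\const{card}\#\TT_\star$. Thus, $N_{\ell-n}\ge\const{card}N_\star$, and we conclude that $\eta_\ell\le\const{lin}\rho_{\rm lin}^n\eta_{\ell-n}\le\eta_\star$.

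{\bf Step~4:} We prove~\eqref{eq:rates}. For $N:=\lfloor N_\ell/\const{card}\rfloor$, we have $N_\ell+1\le\const{card}(N+1)$, and~\eqref{eq:instance} applies to all $\TT_\star\in\T_N$. This gives the upper bound. For the lower bound, let $N\in\N_0$. If $N_\ell\le N$ for all $\ell$, then $\min_{\T_N}\eta_\coarse=0$ by~\eqref{eq:linear}. Otherwise, $N_\ell\le N<N_{\ell+1}$ for some $\ell$. Then $\min_{\T_N}\eta_\coarse\le\eta_\ell$ and $N+1\le\const{son}\#\TT_\ell\le\const{son}\#\TT_0\,(N_\ell+1)$.
\end{proof}

\begin{remark}
By~\eqref{eq:reliability}, the theorem remains true, with other constants, if $\eta$ is replaced by the total error. For~\eqref{eq:instance1}, one only has to increase $n$ in Step~3. In particular, $\norm{u-u_\ell}{H^1(\Omega)}\lesssim\err_\star$ whenever $\const{cmp}\#\TT_\star\le\#\TT_\ell$. As in~\cite{gr24}, the benchmark $\err_\star$ involves both components $u_1$ and $u_2$, and not only their sum.
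\end{remark}

\section{Properties of the estimator}\label{sec:properties}

We verify (P1) in Section~\ref{sec:meet}, and the remainder of this section is devoted to (P2). If $\TT_\fine$ arises from $\TT_\coarse$ by $N$ bisections, then the fields $Y_i$ in Proposition~\ref{prop:error} consist of $N$ multilevel terms, up to an error of size $\eta_\fine$. In Sections~\ref{sec:multilevel}--\ref{sec:projections}, we show that the operators in~\eqref{eq:error} nearly preserve this sparsity. In Sections~\ref{sec:deviation}--\ref{sec:concentration}, we pass from sparse fields to error indicators.

\subsection{Stability under common coarsening}\label{sec:meet}
By Lemma~\ref{lem:meet}, each element of $\TT_\wedge$ belongs to $\TT_a$ or to $\TT_b$. Since $E_\wedge$ acts elementwise, \eqref{eq:cea} and~\eqref{eq:reliability} give
\begin{equation*}
\norm{\nabla(\uu-\uu_\wedge)}{\Omega}^2\lesssim\norm{(1-E_\wedge)\nabla\uu}{\Omega}^2\le\norm{(1-E_a)\nabla\uu}{\Omega}^2+\norm{(1-E_b)\nabla\uu}{\Omega}^2\lesssim\eta_a^2+\eta_b^2 .
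\end{equation*}
We apply~\eqref{eq:stability} to $\TT_\wedge\le\TT_a$ and to $\TT_\wedge\le\TT_b$ and obtain
\begin{align*}
\eta_\wedge&\le\eta_\wedge(\TT_\wedge\cap\TT_a)+\eta_\wedge(\TT_\wedge\cap\TT_b)\\
&\lesssim\eta_a+\eta_b+\norm{\nabla(\uu_a-\uu_\wedge)}{\Omega}+\norm{\nabla(\uu_b-\uu_\wedge)}{\Omega}\lesssim\eta_a+\eta_b .
\end{align*}
This is (P1).\hfill$\square$

\subsection{Multilevel expansions}\label{sec:multilevel}
Set $W_\Omega:=\PP^{p-1}(\TT_0)^d$. For any other cell $S$, let $W_S$ consist of all fields that vanish outside $S$, are polynomials of degree at most $p-1$ on both children of $S$, and are orthogonal to $\PP^{p-1}(S)^d$. Then $L^2(\Omega)^d$ is the orthogonal sum of all $W_S$. Let $D_S$ be the orthogonal projection onto $W_S$. For a set $\Lambda$ of cells and for $n\in\mathbb Z$, we write
\begin{equation*}
D_\Lambda:=\sum_{S\in\Lambda}D_S\quad\text{and}\quad D^n:=\sum_{\gen S=n}D_S,\quad\text{and we note that}\quad E_\coarse=D_{\II_\coarse}.
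\end{equation*}
A field is \emph{$N$-sparse} if $F=D_\Lambda F$ with $\#\Lambda\le N$. The distance of $F$ to the $N$-sparse fields is
\begin{equation*}
\sigma_N(F):=\min_{\#\Lambda\le N}\norm{F-D_\Lambda F}{\Omega},
\end{equation*}
and it satisfies $\sigma_{N+N'}(F+F')\le\sigma_N(F)+\sigma_{N'}(F')$.

A linear operator $A$ from a subspace of $L^2(\Omega)^d$ to $L^2(\Omega)^d$, which may depend on a mesh, is called \emph{sparsity preserving} if the following holds. For each $\eps>0$, there is $M\in\N$, depending only on $\eps$, $\Omega$, $\TT_0$, and $p$, such that
\begin{equation}\label{eq:sparse}
\norm{AF}{\Omega}\lesssim\norm{F}{\Omega}\quad\text{and}\quad\sigma_{MN}(AF)\lesssim\sigma_N(F)+\eps\norm{F}{\Omega}
\end{equation}
for all $N\in\N$ and all $F$ in the domain of $A$. The hidden constants must not depend on $\eps$. Sums and compositions of sparsity preserving operators are sparsity preserving. The identity and $E_\coarse=D_{\II_\coarse}$ are examples.

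We need the following strengthened Cauchy--Schwarz inequality. Let $S\ne\Omega$ be a cell that is a union of elements of a mesh $\TT_\coarse$. Then, for $\psi\in H^1(S)$ and $\chi\in\PP^{p-1}(S)^d$,
\begin{equation}\label{eq:scs}
|\inner{\nabla\psi}{\chi}{S}|\lesssim\norm{\chi}{S}\Big(\sum_{T\in\TT_\coarse,\,T\subseteq S}\frac{h_T}{h_S}\,a_T(\psi)^2\Big)^{1/2}.
\end{equation}
To see this, integrate by parts on $S$. Then use $\norm{\psi}{S}^2\le\sum_Th_T^2a_T(\psi)^2$ and $\norm{\psi}{\partial S}^2\lesssim\sum_Th_Ta_T(\psi)^2$, together with the inverse estimate $h_S\norm{\operatorname{div}\chi}{S}+h_S^{1/2}\norm{\chi}{\partial S}\lesssim\norm{\chi}{S}$.

\subsection{The Scott--Zhang error}

\begin{lemma}\label{lem:X}
The operator $X_\coarse$ is sparsity preserving.
\end{lemma}

\begin{proof}
Let $F=(1-E_\coarse)\nabla v$ and $\psi:=(1-J_\coarse)v$, so that
\begin{equation*}
X_\coarse F=\nabla\psi=F+\sum_{S\in\II_\coarse}D_S\nabla\psi .
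\end{equation*}
Choose $\Lambda$ with $\#\Lambda\le N$ and $\norm{F-D_\Lambda F}{\Omega}=\sigma_N(F)$. We may assume that $\Lambda\cap\II_\coarse=\emptyset$, so that each cell of $\Lambda$ lies in an element of $\TT_\coarse$. Let $\RR$ be the set of all $T\in\TT_\coarse$ whose patch contains a cell of $\Lambda$. Then $\#\RR\lesssim N$, and Lemma~\ref{lem:local} gives
\begin{equation*}
\sum_{T\in\TT_\coarse\setminus\RR}a_T(\psi)^2\lesssim\sigma_N(F)^2\quad\text{and}\quad\sum_{T\in\RR}a_T(\psi)^2\lesssim\norm{F}{\Omega}^2 .
\end{equation*}
For $S\in\II_\coarse$, we apply~\eqref{eq:scs} with $\chi=D_S\nabla\psi$ on each child of $S$. This shows that
\begin{equation*}
\norm{D_S\nabla\psi}{\Omega}^2\lesssim\sum_{T\in\TT_\coarse,\,T\subseteq S}2^{-(\gen T-\gen S)/d}a_T(\psi)^2 .
\end{equation*}
Given $L\in\N$, let $\Lambda'\subseteq\II_\coarse$ consist of the $L$ nearest ancestors of each $T\in\RR$. Then $\#\Lambda'\lesssim LN$. Summing a geometric series over the ancestors of each $T$, we find
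\begin{equation*}
\sum_{S\in\II_\coarse\setminus\Lambda'}\norm{D_S\nabla\psi}{\Omega}^2\lesssim\sigma_N(F)^2+2^{-L/d}\norm{F}{\Omega}^2 .
\end{equation*}
For $2^{-L/d}\le\eps^2$, the sparse field $D_\Lambda F+D_{\Lambda'}\nabla\psi$ thus approximates $X_\coarse F$ as required in~\eqref{eq:sparse}.
\end{proof}

\subsection{The Galerkin projections and the double-layer potential}\label{sec:projections}
For $\UU\in\T$, set $\UU^{(0)}:=\UU$ and $\UU^{(k+1)}:=\refine(\UU^{(k)},\UU^{(k)})$. We denote the orthogonal projection onto $\PP^{p-1}(\UU^{(k)})^d$ by $E_\UU^{(k)}$. In the next lemma, the meshes $\UU$ and $\TT_\coarse$ are unrelated.

\begin{lemma}\label{lem:smoothing}
There is a decreasing and summable sequence $(\gamma_k)_{k\in\N_0}$, depending only on $\Omega$, $\TT_0$, and $p$, such that, for all $\UU,\TT_\coarse\in\T$ and all $A\in\{P_\coarse,P^0_\coarse,Q\}$,
\begin{equation*}
\norm{(1-E_\UU^{(k)})AF}{\Omega}\le\gamma_k\norm{F}{\Omega}\quad\text{for all }F\in\PP^{p-1}(\UU)^d\text{ and }k\in\N_0 .
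\end{equation*}
\end{lemma}

\begin{proof}
In Steps~1--2, let $A\in\{P_\coarse,P_\coarse^0\}$, and let $V$ stand for $\Sp$ or $\Sp_0$ accordingly. The meshes $\TT^k:=\TT_\coarse\wedge\UU^{(k)}$ increase with $k$. Let $A_k$ be the orthogonal projection onto $\nabla V(\TT^k)$, and set $\delta_k:=\norm{AF-A_kF}{\Omega}$. Since $A_kF\in\PP^{p-1}(\UU^{(k)})^d$, it suffices to estimate $\delta_k$. By orthogonality,
\begin{equation}\label{eq:pythagoras}
\delta_0\le\norm{F}{\Omega}\quad\text{and}\quad\norm{A_kF-A_jF}{\Omega}^2=\delta_j^2-\delta_k^2\quad\text{for }j\le k .
\end{equation}

{\bf Step~1:} Fix $k$ and write $AF-A_kF=\nabla v$ with $v\in V(\TT_\coarse)$. We construct $v_k\in V(\TT^k)$ such that $\psi:=v-v_k$ satisfies
\begin{equation}\label{eq:psi}
\sum_{T\in\UU^{(k)}}a_T(\psi)^2\lesssim\delta_k^2 .
\end{equation}
Let $J$ be a Scott--Zhang projection on $\TT^k$. At a Lagrange point $\y$ of $\TT^k$, we set $v_k(\y):=v(\y)$ if $\y\in\overline T$ for some $T\in\TT^k\cap\TT_\coarse$, and $v_k(\y):=(Jv)(\y)$ otherwise. Then $v_k\in V(\TT^k)$. In the first case, $v-Jv$ is a polynomial on $T$, so that $|(v_k-Jv)(\y)|\lesssim h_T^{-d/2}\norm{v-Jv}{T}$. Scaling and Lemma~\ref{lem:local} yield
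\begin{equation*}
\sum_{T\in\TT^k}a_T(\psi)^2\lesssim\sum_{T\in\TT^k}a_T(v-Jv)^2\lesssim\norm{\nabla v}{\Omega}^2=\delta_k^2 .
\end{equation*}
By construction, $\psi$ vanishes on all elements of $\TT^k\cap\TT_\coarse$. The other elements of $\TT^k$ belong to $\UU^{(k)}$ by Lemma~\ref{lem:meet}. This proves~\eqref{eq:psi}.

{\bf Step~2:} Let $j\le k$. Galerkin orthogonality on $\TT_\coarse$ and on $\TT^k$ gives
\begin{equation*}
\delta_k^2=\inner{F-A_kF}{\nabla v}{\Omega}=\inner{F-A_jF}{\nabla\psi}{\Omega}+\inner{A_jF-A_kF}{\nabla\psi}{\Omega}.
\end{equation*}
The field $F-A_jF$ lies in $\PP^{p-1}(\UU^{(j)})^d$ and has norm at most $\norm{F}{\Omega}$. We apply~\eqref{eq:scs} on each $S\in\UU^{(j)}$ with the mesh $\UU^{(k)}$, for which $h_T/h_S\le2^{-(k-j)/d}$. Together with~\eqref{eq:pythagoras} and~\eqref{eq:psi}, this gives a uniform constant $C$ with
\begin{equation*}
\delta_k^2\le C\big(2^{-(k-j)/d}\norm{F}{\Omega}^2+\delta_j^2-\delta_k^2\big).
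\end{equation*}
With $\lambda:=C/(1+C)<1$, this reads $\delta_k^2\le\lambda(\delta_j^2+2^{-(k-j)/d}\norm{F}{\Omega}^2)$. We use this inequality $n$ times with $k-j=n$ and obtain
\begin{equation*}
\delta_{n^2}^2\le\big(\lambda^n+(1-\lambda)^{-1}2^{-n/d}\big)\norm{F}{\Omega}^2 .
\end{equation*}
Since $\delta_k$ is nonincreasing, $\delta_k\lesssim\exp(-c\sqrt k)\norm{F}{\Omega}$ with a uniform $c>0$.

{\bf Step~3:} Let $A=Q$ and $T\in\UU$, and let $\omega$ be the patch of $T$ in $\UU$. We split $F=F_{\rm near}+F_{\rm far}$, where $F_{\rm near}$ equals $F$ on $\omega$ and vanishes elsewhere. A polynomial on a simplex, extended by zero, lies in $H^{1/4}(\R^d)$. Since $\widetilde Q$ is a Fourier multiplier of norm $1$, scaling shows for the Sobolev--Slobodeckij seminorm that
\begin{equation*}
|\widetilde QF_{\rm near}|_{H^{1/4}(\R^d)}\le|F_{\rm near}|_{H^{1/4}(\R^d)}\lesssim h_T^{-1/4}\norm{F}{\omega}.
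\end{equation*}
The field $\widetilde QF_{\rm far}$ is harmonic in $B_T$. The interior estimate for harmonic functions gives
\begin{equation*}
h_T\norm{\nabla\widetilde QF_{\rm far}}{T}\lesssim\norm{\widetilde QF_{\rm far}}{B_T}\le\norm{\widetilde QF}{B_T}+\norm{F}{\omega}.
\end{equation*}
The elements of $\UU^{(k)}$ inside $T$ have size at most $2^{-k/d}h_T$. On each of them, we apply the Poincar\'e inequality of order $1/4$ to the near field and of order $1$ to the far field. This yields
\begin{equation*}
\norm{(1-E_\UU^{(k)})QF}{T}\lesssim2^{-k/(4d)}\big(\norm{F}{\omega}+\norm{\widetilde QF}{B_T}\big).
\end{equation*}
We square, sum over $T\in\UU$, and use the bounded overlap of the patches and of the sets $B_T$.
\end{proof}

Lemma~\ref{lem:smoothing} limits how much these operators transfer from coarse to fine scales. Since they are self-adjoint, it also limits the transfer in the opposite direction.

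\begin{proposition}\label{prop:sparse}
The operators $P_\coarse$, $P_\coarse^0$, and $Q$ are sparsity preserving.
\end{proposition}

\begin{proof}
Let $A$ be one of these operators. It is self-adjoint and has norm at most $1$.

{\bf Step~1:} We show that distant generations interact weakly. Given $n\ge-1$, start from $\TT_0$ and mark all elements of generation at most $n$ until none is left. Call the resulting mesh $\UU$. The range of $D^n$ lies in $\PP^{p-1}(\UU)^d$. By (R1), all elements of $\UU^{(k)}$ have generation at most $n+(k+1)\const{loc}$. For $n'\ge n+(k+1)\const{loc}$, we thus have $D^{n'}E_\UU^{(k)}=0$, and Lemma~\ref{lem:smoothing} shows that $\|D^{n'}AD^n\|\le\gamma_k$. By self-adjointness, the same bound holds for $D^nAD^{n'}$. Hence, there is a fixed summable sequence $(\beta_i)$ with $\|D^{n'}AD^n\|\le\beta_{|n-n'|}$. By orthogonality, the operator $\sum_nD^{n+i}AD^n$ has norm at most $\beta_{|i|}$ for each $i\in\mathbb Z$. Given $\eps>0$, we can therefore fix $L\in\N$ such that
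\begin{equation}\label{eq:band}
\Big\|A-\sum_{|i|\le L}\sum_nD^{n+i}AD^n\Big\|\le\eps .
\end{equation}

{\bf Step~2:} Let $\Lambda$ be a finite nonempty set of cells. We construct $\UU\in\T$ whose ancestor set contains $\Lambda$ and such that, for each $k$, the ancestor set of $\UU^{(k)}$ has at most $C(k)\#\Lambda$ cells in each generation. The constant $C(k)$ depends only on $k$ and $\TT_0$.

Let $Z$ contain one point of each cell in $\Lambda$. Starting from $\TT_0$, mark all elements that contain a cell of $\Lambda\setminus\{\Omega\}$, and repeat this until there is no such element. This defines $\UU$. If a cell $S$ is created because $T$ is marked, then (R1) gives $2^{-(\gen T)/d}\lesssim2^{-(\gen S)/d}$ and
\begin{equation*}
\dist(S,Z)\le\dist(S,T)+\diam T+\dist(T,Z)\lesssim2^{-(\gen S)/d}+\dist(T,Z).
\end{equation*}
During the construction of $\UU$, we always have $\dist(T,Z)=0$. By induction on $k$, all elements of $\UU^{(k)}$ and all their ancestors therefore satisfy $\dist(S,Z)\le C'(k)2^{-(\gen S)/d}$. Cells of generation $n$ are disjoint, with volume $\eqsim2^{-n}$ and diameter $\eqsim2^{-n/d}$. A comparison of volumes proves the claim.

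{\bf Step~3:} Let $F=D_\Lambda F$ with $\#\Lambda\le N$, and let $\Lambda_n$ be the set of cells of generation $n$ in $\Lambda$. For each $n$ with $\Lambda_n\ne\emptyset$, let $\UU_n$ be the mesh from Step~2 for $\Lambda_n$. Then $D^nF\in\PP^{p-1}(\UU_n)^d$. Fix $k$ with $(2L+1)\gamma_k\le\eps$ and define
\begin{equation*}
F':=\sum_{|i|\le L}\ \sum_{n:\,\Lambda_n\ne\emptyset}D^{n+i}E_{\UU_n}^{(k)}AD^nF .
\end{equation*}
By Step~2, each summand is $C(k)\#\Lambda_n$-sparse, so that $F'$ is $(2L+1)C(k)N$-sparse. For fixed $i$, orthogonality and Lemma~\ref{lem:smoothing} give
\begin{equation*}
\Big\|\sum_{n:\,\Lambda_n\ne\emptyset}D^{n+i}(1-E_{\UU_n}^{(k)})AD^nF\Big\|_\Omega^2\le\gamma_k^2\sum_n\norm{D^nF}{\Omega}^2=\gamma_k^2\norm{F}{\Omega}^2 .
\end{equation*}
With~\eqref{eq:band}, it follows that $\norm{AF-F'}{\Omega}\le2\eps\norm{F}{\Omega}$. For general $F$, we apply this to a best $N$-sparse approximation $D_\Lambda F$ and use $\norm{A(F-D_\Lambda F)}{\Omega}\le\sigma_N(F)$.
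\end{proof}

\subsection{Local deviations of sparse fields}\label{sec:deviation}
For $F\in L^2(\Omega)^d$ and $T\in\TT_\coarse$, we define the seminorm
\begin{equation*}
\dev_\coarse(F;T):=\begin{cases}\min_{c\in\R^d}\norm{F-c}{\omega_\coarse(T)}&\text{if }\overline T\cap\Gamma=\emptyset,\\ \norm{F}{\omega_\coarse(T)}&\text{otherwise.}\end{cases}
\end{equation*}
For $\RR\subseteq\TT_\coarse$, set $\dev_\coarse(F;\RR)^2:=\sum_{T\in\RR}\dev_\coarse(F;T)^2$. Clearly, $\dev_\coarse(F;\TT_\coarse)\lesssim\norm{F}{\Omega}$.

\begin{lemma}\label{lem:deviation}
For all $\TT_\coarse\in\T$, $F\in L^2(\Omega)^d$, and $L,N\in\N$, there is $\RR\subseteq\TT_\coarse$ with
\begin{equation*}
\#\RR\lesssim2^LN\quad\text{and}\quad\dev_\coarse(F;\TT_\coarse\setminus\RR)\lesssim\sigma_N(F)+2^{-L/(2d)}\norm{F}{\Omega}.
\end{equation*}
\end{lemma}

\begin{proof}
By the triangle inequality, we may assume that $F=D_\Lambda F$ with $\#\Lambda\le N$. Let $\RR$ consist of all $T\in\TT_\coarse$ for which some $S\in\Lambda$ meets $\omega_\coarse(T)$ and satisfies $\gen T\le\gen S+L$. For such a pair, an element $T'$ touching $T$ meets $S$. Either $T'\supseteq S$, or $T'\subseteq S$ and $\gen T'-\gen S\le L+C$ with a uniform $C$. For each $S$, there are $\lesssim2^L$ such $T'$. Hence, $\#\RR\lesssim2^LN$.

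Set $F_n:=D^nF$. We claim that
\begin{equation}\label{eq:layer}
\sum_{T\in\TT_\coarse,\ \gen T=n+i}\dev_\coarse(F_n;T)^2\lesssim2^{-i/d}\norm{F_n}{\Omega}^2\quad\text{for all }i\ge1 .
\end{equation}
On each cell $S$ of generation $n+1$, the field $F_n$ is a polynomial, so that
\begin{equation*}
\norm{F_n}{L^\infty(S)}+h_S\norm{\nabla F_n}{L^\infty(S)}\lesssim|S|^{-1/2}\norm{F_n}{S}.
\end{equation*}
If $T$ does not touch $\Gamma$ and its patch lies in one such $S$, then $\dev_\coarse(F_n;T)^2\lesssim2^{-2i/d}|\omega_\coarse(T)|\,|S|^{-1}\norm{F_n}{S}^2$. These elements contribute $\lesssim2^{-2i/d}\norm{F_n}{\Omega}^2$ to~\eqref{eq:layer}. All other patches in~\eqref{eq:layer} lie within a distance $\lesssim2^{-(n+i)/d}$ of the union of the boundaries $\partial S$, which includes $\Gamma$. In each $S$, this layer has measure $\lesssim2^{-i/d}|S|$. The $L^\infty$-bound and the bounded overlap of the patches now give~\eqref{eq:layer}.

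For $T\notin\RR$, we have $F=\sum_{i>L}F_{\gen T-i}$ on $\omega_\coarse(T)$. By the triangle inequality and~\eqref{eq:layer},
\begin{equation*}
\dev_\coarse(F;\TT_\coarse\setminus\RR)\le\sum_{i>L}\Big(\sum_{T\in\TT_\coarse}\dev_\coarse(F_{\gen T-i};T)^2\Big)^{1/2}\lesssim\sum_{i>L}2^{-i/(2d)}\norm{F}{\Omega}.
\end{equation*}
This concludes the proof.
\end{proof}

\subsection{A local inverse estimate}
The nonlocal term in~\eqref{eq:estimator} also depends on the potential outside $\Omega$, about whose sparsity we have proved nothing. In the following estimate, the exterior enters only with an arbitrarily small factor.

\begin{lemma}\label{lem:inverse}
Let $\TT_\coarse\le\TT_\fine$, let $T\in\TT_\coarse$ have a face on $\Gamma$, and suppose that all elements of $\omega_\coarse(T)$ belong to $\TT_\fine$. Then, for all $z\in\Sp(\TT_\fine)$ and $0<\delta\le1$,
\begin{equation*}
h_T^{1/2}\norm{\nabla_\Gamma(K-1/2)z}{\partial T\cap\Gamma}\lesssim\delta^{-d/2}\big(\norm{\nabla z}{\omega_\coarse(T)}+\norm{Q\nabla z}{T}\big)+\delta\norm{\widetilde Q\nabla z}{B_T}.
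\end{equation*}
\end{lemma}

\begin{proof}
Write $\omega:=\omega_\coarse(T)$. Since $(K-1/2)1$ is constant, we may assume that $z$ vanishes at a vertex of $T$. Inverse estimates give
\begin{equation*}
h_T^{-1}\norm{z}{L^\infty(\omega)}+\norm{\nabla z}{L^\infty(\omega)}\lesssim h_T^{-d/2}\norm{\nabla z}{\omega}.
\end{equation*}
Choose a smooth cut-off function $0\le\zeta\le1$ with $\zeta=1$ on $B_T$ and $|\nabla\zeta|\lesssim h_T^{-1}$ that vanishes where $\dist(\cdot,T)\ge2c_0h_T$. Then $z_{\rm near}:=\zeta z$ is supported in $\overline\omega$, and
\begin{equation}\label{eq:near}
h_T^{1/2}\norm{z_{\rm near}}{H^1(\Gamma)}+\norm{\nabla z_{\rm near}}{\Omega}\lesssim\norm{\nabla z}{\omega}.
\end{equation}
As $K$ is bounded on $H^1(\Gamma)$, this settles the contribution of $z_{\rm near}$.

The function $z_{\rm far}:=z-z_{\rm near}$ vanishes in $B_T\cap\Omega$. Hence, $H:=\widetilde Q\nabla z_{\rm far}$ is harmonic in $B_T$, and $\nabla\KK z_{\rm far}=H$ in $T$ by~\eqref{eq:KQ}. Consequently,
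\begin{equation*}
h_T^{1/2}\norm{\nabla_\Gamma(K-1/2)z_{\rm far}}{\partial T\cap\Gamma}\lesssim h_T^{d/2}\norm{H}{L^\infty(T)}.
\end{equation*}
For $\x\in\overline T$, we compare $H(\x)$ with the mean of $H$ over the simplex $\x+\delta(T-\x)\subseteq T$. With the interior estimate $\norm{\nabla H}{L^\infty(T)}\lesssim h_T^{-1-d/2}\norm{H}{B_T}$, we obtain
\begin{equation*}
h_T^{d/2}|H(\x)|\lesssim\delta^{-d/2}\norm{H}{T}+\delta\norm{H}{B_T}.
\end{equation*}
Finally, $\norm{H-\widetilde Q\nabla z}{\R^d}\le\norm{\nabla z_{\rm near}}{\Omega}\lesssim\norm{\nabla z}{\omega}$ by~\eqref{eq:near}, and the claim follows.
\end{proof}

\subsection{Estimator concentration}\label{sec:concentration}
We prove (P2) in three steps. Let $\TT_\coarse\le\TT_\fine$ and $N:=\#\TT_\fine-\#\TT_\coarse$. If $N=0$, we take $\RR=\emptyset$. So let $N\ge1$, and set $z_i:=u_{i,\fine}-u_{i,\coarse}=e_{i,\coarse}-e_{i,\fine}$. The parameters $\tau,\delta\in(0,1]$ are fixed at the end, and hidden constants do not depend on them.

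{\bf Step~1:} We show that the three fields $F\in\{\nabla z_1,\nabla z_2,Q\nabla z_1\}$ have small deviations outside a small set. The set $\II_\fine\setminus\II_\coarse$ has $N$ cells. By~\eqref{eq:cea} and~\eqref{eq:reliability}, the fields $Y_i=(1-E_\coarse)\nabla u_i$ therefore satisfy
\begin{equation*}
\sigma_N(Y_i)\le\norm{(1-E_\fine)\nabla u_i}{\Omega}\lesssim\eta_\fine\quad\text{and}\quad\norm{Y_i}{\Omega}\lesssim\eta_\coarse .
\end{equation*}
All operators in~\eqref{eq:error} are sparsity preserving by Lemma~\ref{lem:X} and Proposition~\ref{prop:sparse}. Hence, there is $M=M(\tau)$ such that $\sigma_{MN}(\cdot)\lesssim\eta_\fine+\tau\eta_\coarse$ for each of $\nabla e_{1,\coarse}$, $\nabla e_{2,\coarse}$, and $Q\nabla e_{1,\coarse}$. Moreover, $\norm{\nabla e_{i,\fine}}{\Omega}\lesssim\eta_\fine\lesssim\eta_\coarse$. Thus, the three fields $F$ satisfy
\begin{equation*}
\sigma_{MN}(F)\lesssim\eta_\fine+\tau\eta_\coarse\quad\text{and}\quad\norm{F}{\Omega}\lesssim\eta_\coarse .
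\end{equation*}
We apply Lemma~\ref{lem:deviation} to each of them, with $2^{-L/(2d)}\le\tau$, and take the union of the three sets. This gives $\RR_1\subseteq\TT_\coarse$ with
\begin{equation}\label{eq:devsmall}
\#\RR_1\le C(\tau)N\quad\text{and}\quad\dev_\coarse(F;\TT_\coarse\setminus\RR_1)\lesssim\eta_\fine+\tau\eta_\coarse\quad\text{for all three }F .
\end{equation}

{\bf Step~2:} We compare the indicators away from the refined elements. Let $\RR_2$ consist of all $T\in\TT_\coarse$ that touch an element of $\TT_\coarse\setminus\TT_\fine$. Since $\#(\TT_\coarse\setminus\TT_\fine)\le N$, we have $\#\RR_2\lesssim N$. Let $T\in\TT_\coarse\setminus\RR_2$. Then all elements of $\omega_\coarse(T)$ belong to $\TT_\fine$, and $\Pi_\coarse^\Gamma=\Pi_\fine^\Gamma$ on $\partial T\cap\Gamma$. The triangle inequality in~\eqref{eq:estimator} gives
\begin{align*}
\eta_\coarse(T)&\le\eta_\fine(T)+\sum_{i=1}^2\big(h_T\norm{\Delta z_i}{T}+h_T^{1/2}\norm{[\![\partial_{\nn}z_i]\!]}{\partial T\cap\Omega}\big)+h_T^{1/2}\norm{\partial_{\nn}z_1}{\partial T\cap\Gamma}\\
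&\quad+h_T^{1/2}\norm{\nabla_\Gamma(K-1/2)z_1}{\partial T\cap\Gamma}.
\end{align*}
The Laplacians and the jumps do not change if a constant vector is subtracted from $\nabla z_i$. The two terms on $\Gamma$ occur only if $T$ has a face on $\Gamma$, and then $\dev_\coarse(\cdot\,;T)$ is the $L^2$-norm on the patch. Inverse estimates for polynomials and Lemma~\ref{lem:inverse} thus yield
\begin{equation}\label{eq:compare}
\eta_\coarse(T)\lesssim\eta_\fine(T)+\delta^{-d/2}\sum_F\dev_\coarse(F;T)+\delta\norm{\widetilde Q\nabla z_1}{B_T},
\end{equation}
where the sum runs over the three fields from Step~1.

{\bf Step~3:} Set $\RR:=\RR_1\cup\RR_2$. The bounded overlap of the sets $B_T$ gives
\begin{equation*}
\sum_{T\in\TT_\coarse}\norm{\widetilde Q\nabla z_1}{B_T}^2\lesssim\norm{\nabla z_1}{\Omega}^2\lesssim\eta_\coarse^2 .
\end{equation*}
We square~\eqref{eq:compare}, sum over $T\in\TT_\coarse\setminus\RR$, and use~\eqref{eq:devsmall}. The result is
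\begin{equation*}
\eta_\coarse(\TT_\coarse\setminus\RR)\le C\delta^{-d/2}\eta_\fine+C(\delta^{-d/2}\tau+\delta)\eta_\coarse
\end{equation*}
with a uniform constant $C$. Given $\eps>0$, we choose first $\delta$ and then $\tau$ such that $C(\delta^{-d/2}\tau+\delta)\le\eps$. This proves (P2) and completes the proof of Theorem~\ref{thm:main}.\hfill$\square$

\section{Further results}\label{sec:further}

\subsection{Sharpness of the parameter range}

\begin{proposition}
For $\theta=1$, there are no constants independent of the data for which~\eqref{eq:instance} or~\eqref{eq:instance1} holds.
\end{proposition}

\begin{proof}
Let $n$ be large. Starting from $\TT_0$, we mark one element of maximal generation in each of $n$ steps. This gives a mesh $\TT_\star$ with $\#\TT_\star\lesssim n$ and an element $T_\star$ with $\gen T_\star\ge n$. Set $\ell:=\lceil2\log_2n\rceil$. The mesh $\TT_0^{(\ell)}$ has at least $n^2$ elements, and by (R1) their generations are at most $\const{loc}\ell<n$.

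Take $g=\phi=0$ and $f=f_0+tf_1$. Here, $f_0$ is supported in $T_\star$, is orthogonal to $\PP^p(T_\star)$, and has $L^2$-norm $1$, and $f_1$ is $\exp(x_1)$ minus its mean over $\Omega$. For $t=0$, both discrete solutions vanish on every mesh in which $T_\star$ is contained in an element $T$, and the estimator equals $h_T$. It is therefore $\lesssim2^{-n/d}$ on $\TT_\star$ and $\gtrsim2^{-\const{loc}\ell/d}$ on $\TT_0^{(\ell)}$. By continuity, these bounds persist for small $t>0$.

For such $t$, the function $f$ is not a polynomial on any cell of generation less than $n$. Thus, all indicators are positive in the first $\ell$ steps, and $\theta=1$ forces $\TT_\ell=\TT_0^{(\ell)}$. As $n\to\infty$, both $\#\TT_\ell/\#\TT_\star$ and $\eta_\ell/\eta_\star$ tend to infinity.
\end{proof}

\subsection{The Poisson problem}
Let now $d\ge2$ be arbitrary and $f\in L^2(\Omega)$. Let $u\in H_0^1(\Omega)$ solve $-\Delta u=f$, let $u_\coarse\in\Sp_0(\TT_\coarse)$ be its Galerkin approximation, and set
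\begin{equation*}
\eta_\coarse(T)^2:=h_T^2\norm{f+\Delta u_\coarse}{T}^2+h_T\norm{[\![\partial_{\nn}u_\coarse]\!]}{\partial T\cap\Omega}^2 .
\end{equation*}

\begin{theorem}
For every $0<\theta<1$, Algorithm~\ref{alg} with these discrete solutions and indicators satisfies all assertions of Theorem~\ref{thm:main}.
\end{theorem}

\begin{proof}
Proposition~\ref{prop:known} and linear convergence~\eqref{eq:linear} are classical in this setting, with $u$ in place of $\uu$ and with the oscillation of $f$ only; see~\cite{ckns08,cfpp14}. Since $J_\coarse u\in\Sp_0(\TT_\coarse)$, we have
\begin{equation*}
\nabla(u-u_\coarse)=(1-P_\coarse^0)X_\coarse(1-E_\coarse)\nabla u .
\end{equation*}
This identity replaces~\eqref{eq:error} and implies~\eqref{eq:cea}. Lemmas~\ref{lem:meet} and~\ref{lem:local} and Sections~\ref{sec:meet}--\ref{sec:deviation} do not use $d\le3$. Hence, (P1) holds. The proof of (P2) is that of Section~\ref{sec:concentration}, with the single field $F=\nabla(u_\fine-u_\coarse)$ and without the terms on $\Gamma$. The proof of Theorem~\ref{thm:main} then applies unchanged.
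\end{proof}

\begin{thebibliography}{99}\small

\bibitem{alpert93} B.~K. Alpert. A class of bases in $L^2$ for the sparse representation of integral operators. \emph{SIAM J. Math. Anal.} 24, 1993.

\bibitem{affkmp17} M.~Aurada, M.~Feischl, T.~F\"uhrer, M.~Karkulik, J.~M. Melenk, and D.~Praetorius. Local inverse estimates for non-local boundary integral operators. \emph{Math. Comp.} 86, 2017.

\bibitem{afkpp13} M.~Aurada, M.~Feischl, J.~Kemetm\"uller, M.~Page, and D.~Praetorius. Each $H^{1/2}$-stable projection yields convergence and quasi-optimality of adaptive FEM with inhomogeneous Dirichlet data in $\R^d$. \emph{ESAIM Math. Model. Numer. Anal.} 47, 2013.

\bibitem{bdd04} P.~Binev, W.~Dahmen, and R.~DeVore. Adaptive finite element methods with convergence rates. \emph{Numer. Math.} 97, 2004.

\bibitem{cfpp14} C.~Carstensen, M.~Feischl, M.~Page, and D.~Praetorius. Axioms of adaptivity. \emph{Comput. Math. Appl.} 67, 2014.

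\bibitem{ckns08} J.~M. Casc\'on, C.~Kreuzer, R.~H. Nochetto, and K.~G. Siebert. Quasi-optimal convergence rate for an adaptive finite element method. \emph{SIAM J. Numer. Anal.} 46, 2008.

\bibitem{cdd01} A.~Cohen, W.~Dahmen, and R.~DeVore. Adaptive wavelet methods for elliptic operator equations: convergence rates. \emph{Math. Comp.} 70, 2001.

\bibitem{dk21} L.~Diening and C.~Kreuzer. On the threshold condition for D\"orfler marking. \emph{Comput. Methods Appl. Math.} 21, 2021.

\bibitem{dks16} L.~Diening, C.~Kreuzer, and R.~Stevenson. Instance optimality of the adaptive maximum strategy. \emph{Found. Comput. Math.} 16, 2016.

\bibitem{ds26} L.~Diening and J.~Storn. Optimal AFEM convergence for any bulk parameter smaller than one. arXiv:2610.39719, 2026.

\bibitem{doerfler96} W.~D\"orfler. A convergent adaptive algorithm for Poisson's equation. \emph{SIAM J. Numer. Anal.} 33, 1996.

\bibitem{feischl22} M.~Feischl. Inf-sup stability implies quasi-orthogonality. \emph{Math. Comp.} 91, 2022.

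\bibitem{fkmp13} M.~Feischl, M.~Karkulik, J.~M. Melenk, and D.~Praetorius. Quasi-optimal convergence rate for an adaptive boundary element method. \emph{SIAM J. Numer. Anal.} 51, 2013.

\bibitem{fk90} D.~R. Fredkin and T.~R. Koehler. Hybrid method for computing demagnetizing fields. \emph{IEEE Trans. Magn.} 26, 1990.

\bibitem{gss14} D.~Gallistl, M.~Schedensack, and R.~Stevenson. A remark on newest vertex bisection in any space dimension. \emph{Comput. Methods Appl. Math.} 14, 2014.

\bibitem{gr24} G.~Gantner and M.~Ruggeri. Optimal convergence rates of an adaptive hybrid FEM-BEM method for full-space linear transmission problems. arXiv:2402.07040, 2024.

\bibitem{ip21} M.~Innerberger and D.~Praetorius. Instance-optimal goal-oriented adaptivity. \emph{Comput. Methods Appl. Math.} 21, 2021.

\bibitem{ks16} C.~Kreuzer and M.~Schedensack. Instance optimal Crouzeix--Raviart adaptive finite element methods for the Poisson and Stokes problems. \emph{IMA J. Numer. Anal.} 36, 2016.

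\bibitem{li26} Y.~Li. Rate optimality of AFEM with maximum marking. arXiv:2611.03387, 2026.

\bibitem{mclean00} W.~McLean. \emph{Strongly elliptic systems and boundary integral equations}. Cambridge University Press, 2000.

\bibitem{sz90} L.~R. Scott and S.~Zhang. Finite element interpolation of nonsmooth functions satisfying boundary conditions. \emph{Math. Comp.} 54, 1990.

\bibitem{stevenson07} R.~Stevenson. Optimality of a standard adaptive finite element method. \emph{Found. Comput. Math.} 7, 2007.

\bibitem{stevenson08} R.~Stevenson. The completion of locally refined simplicial partitions created by bisection. \emph{Math. Comp.} 77, 2008.

\bibitem{veeser16} A.~Veeser. Approximating gradients with continuous piecewise polynomial functions. \emph{Found. Comput. Math.} 16, 2016.

\bibitem{xu92} J.~Xu. Iterative methods by space decomposition and subspace correction. \emph{SIAM Rev.} 34, 1992.

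\end{thebibliography}
\end{document}
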